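\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ph}{\varphi}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title{Helfrich's elastic law for stacks of non-intersecting membranes
using zeros estimates and localized bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

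\begin{document}
\maketitle

\begin{abstract}
Physicists have accepted since 1978 that collisions alone give a stack of fluid
membranes the elasticity of a smectic liquid crystal, but a proof has been lacking.
This article gives one for lattice membranes of dimension $d=2,3$ with a uniformly
convex bending energy. At mean spacing $D$, we show that the structure factor of the
stack lies between two constant multiples of $(|q|^4+\ell^{-4}\kappa^2)^{-1}$, where
$\ell=D^{2/(4-d)}$. The constants are independent of the wave vector, the spacing and
the size of the system. For $d=2$ this yields Landau--Peierls fluctuations, with
variance of order $D^2\log(N/\ell)$. For one membrane between two hard walls we
obtain exponential decay of correlations on the scale $\ell$. The proofs carry the
localization argument for kernel Lagrange functions in \cite{HNRW} over to the
Helffer--Sj\"ostrand vector field, with points of contact in place of interpolation
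nodes.
\end{abstract}

\section{Introduction}
This article determines, up to constants, the thermal fluctuations of membranes which
resist bending and which interact only by being unable to cross. Such membranes are
the standard model for lamellar phases of uncharged bilayers. Helfrich \cite{Helfrich}
argued that the entropy lost in collisions acts as a spring between neighboring
layers, of stiffness proportional to $D^{-4}$ per unit area when the mean spacing is
$D$. The stack should then have the logarithmic fluctuations of a smectic
\cite{Caille}, with an amplitude proportional to $D^2$. These predictions are
supported by X-ray scattering \cite{Safinya} and by simulation \cite{JK}.

The estimates we prove concern $n$ ordered membranes over a $d$-dimensional lattice
torus of side $N$. Write $kD+\ph^k(x)$ for the height of the $k$th membrane, and $q$
and $\kappa$ for the wave numbers dual to $x$ and $k$. For $d=2,3$ we show that
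\begin{equation}\label{template}
\frac{c}{|q|^4+\ell^{-4}\kappa^2}\le \E|\widehat\ph(q,\kappa)|^2\le
\frac{C}{|q|^4+\ell^{-4}\kappa^2},\qquad \ell=D^{2/(4-d)} .
\end{equation}
For a single membrane confined to $|\ph|\le D$ we show that
\begin{equation}\label{template2}
|\Cov(\ph(x),\ph(y))|\le CD^2e^{-c|x-y|/\ell}.
\end{equation}
In the physical dimension $d=2$ we have $\ell=D$, and \eqref{template} is Helfrich's
law.

The rigorous literature on confined surfaces deals mostly with gradient energies, for
which correlation inequalities and random walk representations are available; see
\cite{BEF,Velenik}. These tools fail for bending energies. For one Gaussian membrane,
the free energy between two walls was studied in \cite{Sakagawa}, and the probability
of staying above one wall in \cite{BDKS}. Exponential decay produced by a different
mechanism, pinning, was proved in \cite{BCK} for $d\ge5$ and in \cite{Schweiger} for
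$d\ge4$. Unconstrained membranes with convex energy are treated in \cite{Thoma}. The
closest result to \eqref{template2} that we know is Klartag's inequality for
log-concave measures on a cube \cite{Klartag}. It gives the confined membrane a
Poincar\'e constant $e^{CD^2}$, uniformly in the volume. We obtain the sharp order
$\ell^4$. For the stack we know of no earlier proof of either inequality in
\eqref{template}, even with constants depending on $D$.

The difficulty is that the term $\ell^{-4}\kappa^2$ is absent from the energy. Inside
the set of allowed configurations the layers do not interact, so bounds in terms of
the Hessian give only $|q|^{-4}$. We are thus faced with the following question.
\begin{quotation}
How can a hard constraint, which is almost surely inactive, produce a coercive term
of the correct size?
\end{quotation}

Our answer comes from kernel interpolation. Hangelbroek, Narcowich, Rieger and Ward
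\cite{HNRW}, building on \cite{Matveev,HNW}, localize the Lagrange functions of
surface splines by combining three facts. When the order of the energy exceeds $d/2$,
a wide bump of height one has little energy. A function with well spread zeros is
controlled by its highest derivatives \cite{NWW}. Finally, this control turns into
exponential decay once the minimizer is compared with a cut-off copy of itself. The
localized functions that result form a stable basis.

Here the Lagrange function is replaced by the vector field $u$ which represents
covariances in the Helffer--Sj\"ostrand formula \cite{HS,NS}. It is tangent to the
boundary of configuration space, so $u^{k+1}-u^k$ vanishes where layers $k$ and $k+1$
touch. We create such a zero by pushing one layer along a bump of width about $\ell$
until it meets the next. The bump estimate shows that this costs bounded energy, and
stability allows all the bumps to be used at once. The zeros estimate then supplies
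the missing term. We have no control over the place of contact within the support of
the bump, and so it is essential that this estimate holds for scattered zeros.

Three further ideas are borrowed. Bounding the Helffer--Sj\"ostrand form by
one-dimensional problems is due to Helffer \cite{Helffer}, who uses coordinate
directions. We carry out the cut-off step with exponential weights, as in \cite{CT}; a
related argument, attributed there to Maz'ya, is used in \cite{BCK}. Our lower bound
is of Mermin--Wagner type, with a deformation that is rigid across nearly active
constraints, as in \cite{Richthammer,MP}.

\subsection{Overview and outline}
Section 2 defines the two models and collects what we need about log-concave measures.

Section 3 introduces the localized bumps, proves their zeros and stability estimates,
and applies them to one membrane between two walls.

Section 4 treats the stack. We first prove the upper bound in \eqref{template}. This
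is used to show that long chains of near contacts are rare, which leads to the lower
bound.

The main results, Theorems \ref{main} and \ref{main_slab}, are assembled in Section 5,
together with their corollaries. Technical lemmas are proved in two appendices.

\section{Background: membranes with hard constraints}
Throughout, $d\in\{2,3\}$, $D\ge1$, and
$$\alpha:=2-d/2,\qquad \ell:=D^{1/\alpha},\qquad\text{so that}\qquad
D^2=\ell^{2\alpha}=\ell^{4-d}.$$
The bending potential $V$ is smooth and even, with $\lambda^{-1}\le V''\le\lambda$.
The Gaussian case is $V(t)=t^2/2$. Positive constants $c,C$ depend only on $d$ and
$\lambda$, and $a\asymp b$ means $cb\le a\le Cb$.

\subsection{Smoothness norms on the lattice}
Let $\T=(\Z/N\Z)^d$, where $N\ge\max(\ell,3)$. Distances and closed balls $B(x,R)$
refer to the maximum norm. We write $\nabla_i$ for forward differences,
$\nabla^2v=(\nabla_i\nabla_jv)_{i,j}$, and $\Delta v(x)=\sum_{y\sim x}(v(y)-v(x))$.
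The Euclidean norm and inner product are $\|\cdot\|$ and
$\langle\cdot,\cdot\rangle$, and $\|\cdot\|_B$ is the Euclidean norm over a set $B$.
On $\T$ we have $\|\nabla^2v\|=\|\Delta v\|$. Our basic norm is
$$\|v\|_\ell^2:=\|\Delta v\|^2+\ell^{-4}\|v\|^2 .$$
Wave numbers $q\in\frac{2\pi}{N}\Z^d$ are taken in $(-\pi,\pi]^d$, and Fourier
transforms are unitary. Since $d<4$ and $N\ge\ell$, we have
$N^{-d}\sum_q(|q|^4+\ell^{-4})^{-1}\le C\ell^{4-d}$ and
$N^{-d}\sum_{q\ne0}|q|^{-4}\le CN^{4-d}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{sobolev}
\|v\|_\infty\le CD\|v\|_\ell,\qquad \max v-\min v\le CN^\alpha\|\Delta v\| .
\end{equation}
The following local version is proved in Appendix \ref{appA}.

\begin{lemma}\label{morrey}
For $v:\Z^d\to\R$ and an integer $R\ge1$ there is an affine function $p$ with
$p(0)=v(0)$ such that, for $y,y'\in B(0,3R)$,
$$|(v-p)(y)-(v-p)(y')|\le CR^\alpha(|y-y'|/R)^{1/2}\,\|\nabla^2v\|_{B(0,4R)} .$$
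\end{lemma}

Fix a smooth $\eta:\R^d\to[0,1]$, supported in $(-1,1)^d$ and equal to $1$ on
$[-\frac12,\frac12]^d$. For an integer $h\ge1$ put
$\omega_h(x)=\eta(x/h)/\sum_{y\in\Z^d}\eta(y/h)$. This is a probability kernel on
$\Z^d$, supported in $|x|<h$, with $|\nabla^i\omega_h|\le Ch^{-d-i}$ for $i=0,1,2$.

\subsection{The two models}\label{models}
Each model has a space $X$ of configurations, an energy $\cH$, and a family of affine
functions on $X$ called \emph{gaps}. Let $K\subset X$ be the polyhedron on which all
gaps are nonnegative. The model is the probability measure $\mu$ with density
proportional to $e^{-\cH}1_K$.

\paragraph{The stack}
Let $n\ge2$, and let $X$ consist of the arrays $\ph=(\ph^k(x))$, $k\in\Z/n\Z$,
$x\in\T$, with total sum zero. Set
$$\cH(\ph)=\sum_{k,x}V(\Delta\ph^k(x)),\qquad g^k(x)=D+\ph^{k+1}(x)-\ph^k(x).$$
Squared norms of arrays are summed over the layers, and
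$\kappa\in\frac{2\pi}n\Z\cap(-\pi,\pi]$. The measure is invariant under shifts of $k$
and of $x$, so $\E\ph=0$. Adding a constant to $\ph$ changes neither $\cH$ nor the
gaps. Any array may therefore be used as a direction in $X$, with the understanding
that its mean is subtracted. This subtraction is an orthogonal projection for
$\|\cdot\|_\ell$.

\paragraph{The slab}
Let $\Lambda\subset\T$, and prescribe arbitrary values of a single membrane $\ph$
outside $\Lambda$. Let $X=\R^\Lambda$, where directions $v\in X$ are extended by zero
to $\T$. Set
$$\cH(\ph)=\sum_{x\in\T}V(\Delta\ph(x)),\qquad g^0(x)=D+\ph(x),\quad
g^1(x)=D-\ph(x)\quad(x\in\Lambda).$$
We call the slab \emph{periodic} if $\Lambda=\T$. In the periodic slab, as in the
stack, every gap has mean $D$.

\paragraph{Soft constraints}
Fix a smooth convex function $\Phi$ which vanishes exactly on $[0,\infty)$ and has
$\Phi''=1$ on $(-\infty,-1]$. For $\tau\ge1$ let $\mu_\tau$ have density proportional
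to $e^{-\cH_\tau}$ on $X$, where
$$\cH_\tau=\cH+\tau\sum_{\text{gaps }g}\Phi(g)+\tau^{-1}\|\ph\|^2 .$$
In both models $\cH+\sum\Phi(g)$ grows quadratically on $X$. For the stack, this is
because $\Delta v=0$ and $v^{k+1}\ge v^k$ for all $k$ force $v$ to be constant. By
dominated convergence, $\mu_\tau\to\mu$ as $\tau\to\infty$, in total variation and
with all moments.

\subsection{Log-concave measures}
We use two standard facts. First, if $Z\not\equiv0$ is an affine function of a
log-concave random vector, then for $t>0$
\begin{equation}\label{tails}
\PP(|Z|\ge t\,\E|Z|)\le Ce^{-ct},\qquad \PP(|Z|\le t\,\E|Z|)\le Ct;
\end{equation}
see \cite[Section 2.4]{BGVV}. Second, by Pr\'ekopa's theorem the density of
$\Delta\ph$ under $\mu$ is $e^{-\sum V}$ times a log-concave function. Gaussian
concentration for uniformly log-concave measures \cite{BL} therefore gives, for all
real $t$,
\begin{equation}\label{conc}
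\E e^{t(G-\E G)}\le e^{\lambda L^2t^2/2}\quad\text{whenever}\quad
|G(\ph)-G(\tilde\ph)|\le L\|\Delta(\ph-\tilde\ph)\| .
\end{equation}

\subsection{Vector fields and covariances}
We give $X$ the inner product of $\|\cdot\|_\ell$, and let $(e_i)$ be an orthonormal
basis. The derivative in the direction $v\in X$ is $\partial_v$. For a vector field
$u:X\to X$ we write $u'$ for its Jacobian and
$\|u'\|_\HS^2=\sum_i\|\partial_{e_i}u\|_\ell^2$. Define
$$\cE(u,v):=\E\Big[\sum_i\langle\partial_{e_i}u,\partial_{e_i}v\rangle_\ell
+\cH''(u,v)\Big],\qquad \cH''(u,v)=\sum V''(\Delta\ph)\,\Delta u\,\Delta v .$$
A subscript $\tau$ indicates that $\mu$ and $\cH$ are replaced by $\mu_\tau$ and
$\cH_\tau$.

The function $\cH_\tau$ is smooth, with Hessian bounded above and below by positive
constants. The Helffer--Sj\"ostrand representation \cite{HS,NS}, written in the
coordinates $(e_i)$, then states the following. For Lipschitz $F$, let $w$ solve
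$\sum_i(-\partial_{e_i}^2w+\partial_{e_i}\cH_\tau\,\partial_{e_i}w)=F-\E_\tau F$.
Its gradient $u_\tau$ belongs to $H^1(\mu_\tau;X)$, and
\begin{equation}\label{HSrep}
\cE_\tau(u_\tau,v)=\E_\tau\partial_vF,\qquad
\Cov_\tau(F,G)=\E_\tau\partial_{u_\tau}G
\end{equation}
for all $v\in H^1(\mu_\tau;X)$ and all Lipschitz $G$. We need two counterparts for
hard constraints. Both are proved in Appendix \ref{appB}.

\begin{lemma}\label{hard}
For every real linear function $F$ on $X$ there is $u\in H^1(K,\mu;X)$ with
$\E\,\partial_uF=\Var F$ and $\cE(u,u)\le\Var F$, whose trace on each facet of $K$ is
parallel to that facet.
\end{lemma}

\begin{lemma}\label{mw}
Let $u$ be a bounded Lipschitz vector field on $X$, possibly complex. Suppose there is
$\epsilon>0$ such that $\partial_ug=0$ on $\{g\le\epsilon\}$ for every gap $g$. Then
for every complex-valued linear function $F$,
$$|\E\,\partial_uF|^2\le\E|F|^2\;
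\E\big[\,|\tr(u'\,\overline{u'})|+\lambda\|\Delta u\|^2\big].$$
\end{lemma}

\section{Localized bumps and first covariance estimates}
\subsection{Zeros and stability estimates}
Let $R\ge\ell$ be an integer. We surround each $x\in\T$ by a family $\Psi_R(x)$ of
$2^d$ bumps, indexed by $\sigma\in\{\pm1\}^d$. If $9R\le N$, they are
$$\psi(y)=\eta\Big(\frac{y-x-2R\sigma}{R}\Big).$$
If $9R>N$, each of them is the constant function $1$. In either case $0\le\psi\le1$,
$\supp\psi\subset B(x,5R)$, and $\psi=1$ at the point $z_\psi:=x+2R\sigma$. Sums over
bumps are always sums over their indices. Put
$$\gamma_\psi(v):=\min_{y\in\supp\psi}|v(y)| .$$

\begin{lemma}\label{bumps}
For all $v:\T\to\R$ and all coefficients $a=(a_{x,\psi})$,
\begin{align}
\|\Delta\psi\|&\le CR^{-\alpha},\label{bump}\\
|v(x)|&\le\sum_{\psi\in\Psi_R(x)}\gamma_\psi(v)+CR^\alpha\|\nabla^2v\|_{B(x,5R)},
\label{zeros}\\
\Big\|\sum_x\sum_{\psi\in\Psi_R(x)}a_{x,\psi}\,\psi\Big\|_\ell
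&\le C\ell^{-2}R^d\|a\|.\label{stable}
\end{align}
\end{lemma}
\begin{proof}
Both $\psi$ and $\Delta\psi$ are supported on at most $CR^d$ sites, and
$|\Delta\psi|\le CR^{-2}$. This gives \eqref{bump}. It also gives
$\sum_y(|\Delta\psi(y)|+\ell^{-2}\psi(y))\le C\ell^{-2}R^d$, so \eqref{stable} follows
from Young's convolution inequality, applied for each $\sigma$.

If $9R>N$, then $B(x,5R)=\T$ and \eqref{zeros} follows from \eqref{sobolev}. Otherwise
take $x=0$. Let $y_\sigma$ attain the minimum for the bump with index $\sigma$, and
let $p$ be as in Lemma \ref{morrey}. The point $y_\sigma$ lies in the orthant with
signs $\sigma$. If $\sigma$ is a sign pattern of the gradient of $p$, then
$p(y_{-\sigma})\le p(0)\le p(y_\sigma)$. Hence
$|v(0)|\le\max_\sigma|p(y_\sigma)|$, and Lemma \ref{morrey} with $y'=0$ bounds
$|(v-p)(y_\sigma)|$ as required.
\end{proof}

Composing $u'$ with the synthesis operator in \eqref{stable} multiplies its
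Hilbert--Schmidt norm by at most $C\ell^{-2}R^d$. Thus every vector field satisfies
\begin{equation}\label{bessel}
\sum_\psi\|\partial_\psi u\|_\infty^2\le CD^2\sum_\psi\|\partial_\psi u\|_\ell^2
\le C\ell^{-d}R^{2d}\|u'\|_\HS^2 ,
\end{equation}
where we used \eqref{sobolev}. For the slab, the sum runs over the bumps of width $R$
supported in $\Lambda$. For the stack, it runs over all bumps of width $R$, placed in
each of the layers in turn.

\subsection{Coercivity between two walls}
\begin{lemma}\label{oned}
Let $U:\R\to\R$ be smooth and convex, with $U''(t)\ge1$ for $|t|\ge2D$. Every
compactly supported Lipschitz function $\gamma$ satisfies
$$\int\gamma^2e^{-U}\le CD^2\int(\gamma'^2+U''\gamma^2)e^{-U}.$$
\end{lemma}
\begin{proof}
Put $f=\gamma e^{-U/2}$. An integration by parts shows that the integral on the right
equals
$$\int f'^2+\big(\tfrac14U'^2+\tfrac12U''\big)f^2\ \ge\
\int f'^2+\tfrac12\int_{|t|\ge2D}f^2 .$$
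For $|t|\le2D$ we have $f(t)^2\le2f(t+4D)^2+8D\int f'^2$. Integrate this over $t$ and
recall that $D\ge1$.
\end{proof}

\begin{proposition}[Coercivity]\label{coercive}
For the slab, $\E_\tau\|u\|_\ell^2\le C\,\cE_\tau(u,u)$ for all $\tau\ge1$ and all
$u\in H^1(\mu_\tau;X)$.
\end{proposition}
\begin{proof}
By density we may take $u$ smooth and compactly supported. We have
$\cH_\tau''(u,u)=\cH''(u,u)+\sum_{y\in\Lambda}W_y\,u(y)^2$, where $W_y\ge0$, and
$W_y\ge1$ if $|\ph(y)|\ge2D$.

Let $\psi$ be a bump of width $R$. If $\supp\psi\not\subset\Lambda$, then
$\gamma_\psi(u)=0$. Otherwise, parametrize each line parallel to $\psi$ by
$t=\ph(z_\psi)$, and let $U$ be the restriction of $\cH_\tau$ to the line. Then $U$
satisfies the hypothesis of Lemma \ref{oned}, and by \eqref{bump},
$$U''\le CR^{-2\alpha}+\sum_{y\in\supp\psi}W_y .$$
Along the line, $\gamma=\gamma_\psi(u)$ satisfies
$|\gamma'|\le\|\partial_\psi u\|_\infty$, and $\gamma\le|u(y)|$ for all
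$y\in\supp\psi$. Applying the lemma and integrating over all lines gives
$$\E_\tau\gamma_\psi(u)^2\le CD^2\,\E_\tau\Big[\|\partial_\psi u\|_\infty^2
+\sum_{y\in\supp\psi}W_y\,u(y)^2+R^{-2\alpha}\gamma_\psi(u)^2\Big].$$
Take $R=\lceil C_1\ell\rceil$, with $C_1$ so large that the last term can be absorbed
on the left. Each site lies in the support of at most $CR^d$ bumps, so \eqref{bessel}
gives
$$\sum_\psi\E_\tau\gamma_\psi(u)^2\le CD^2\ell^d\,\cE_\tau(u,u)
=C\ell^4\,\cE_\tau(u,u).$$
Squaring \eqref{zeros} and summing over $x$ yields
$\|u\|^2\le C\sum_\psi\gamma_\psi(u)^2+CR^4\|\Delta u\|^2$. Since
$\E_\tau\|\Delta u\|^2\le\lambda\,\cE_\tau(u,u)$, the proposition follows.
\end{proof}

\subsection{Exponential decay}
For a Lipschitz function $F$ of the slab configuration, let $F'$ be the vector of
partial derivatives $\partial F/\partial\ph(x)$, extended by zero to $\T$. Put
$$[F]^2:=\E\langle F',(\Delta^2+\ell^{-4})^{-1}F'\rangle .$$
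Then $|\E\,\partial_vF|\le[F]\,(\E\|v\|_\ell^2)^{1/2}$ for every vector field $v$.

\begin{proposition}\label{decay}
For the slab, let $F$ and $G$ be Lipschitz functions depending only on the heights in
$A\subset\Lambda$ and $B\subset\Lambda$, respectively. Then
$$|\Cov(F,G)|\le Ce^{-c\dist(A,B)/\ell}\,[F]\,[G].$$
\end{proposition}
\begin{proof}
It suffices to prove this for $\mu_\tau$, uniformly in $\tau$. Let $r=\dist(A,B)$,
$h=\lceil\ell\rceil$ and $0<\beta\le1$. Define
$$\theta=\frac\beta\ell\;\omega_h*\min\big\{(\dist(\cdot,A)-h)_+,\,(r-2h)_+\big\}.$$
Then $\theta=0$ on $A$ and $\theta=\beta(r-2h)_+/\ell$ on $B$. Moreover
$|\nabla_i\theta|\le\beta/\ell$ and $|\nabla^2\theta|\le C\beta/\ell^2$. For
$v:\T\to\R$,
$$e^{-\theta}\Delta(e^\theta v)(x)-\Delta v(x)
=\sum_{y\sim x}(e^{\theta(y)-\theta(x)}-1)(v(y)-v(x))
+v(x)\sum_{y\sim x}(e^{\theta(y)-\theta(x)}-1).$$
The last sum is $\Delta\theta(x)+O(\beta^2/\ell^2)$. Also
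$\ell^{-2}\|\nabla v\|^2\le\ell^{-2}\|v\|\|\Delta v\|\le\|v\|_\ell^2$. The same
computation applies to $-\theta$, and so
$$\|e^{\mp\theta}\Delta(e^{\pm\theta}v)-\Delta v\|\le C\beta\|v\|_\ell .$$

Now let $v$ be a vector field. Multiplication by $e^{\pm\theta}$ preserves $X$ and
commutes with each $\partial_{e_i}$. In the terms of
$\cE_\tau(e^{-\theta}v,e^\theta v)$ which contain no $\Delta$, the two weights cancel.
Applying the last display to $v$ and to each $\partial_{e_i}v$, and then Proposition
\ref{coercive}, we find
$$|\cE_\tau(e^{-\theta}v,e^\theta v)-\cE_\tau(v,v)|
\le C\beta\,\E_\tau\big[\|v'\|_\HS^2+\|v\|_\ell^2\big]\le\tfrac12\cE_\tau(v,v),$$
once $\beta$ is fixed small enough. Take $v=e^\theta u_\tau$, with $u_\tau$ as in
\eqref{HSrep}. Because $\theta=0$ on $A$,
$$c\,\E_\tau\|v\|_\ell^2\le\tfrac12\cE_\tau(v,v)\le\cE_\tau(u_\tau,e^\theta v)
=\E_\tau\partial_vF\le[F]_\tau(\E_\tau\|v\|_\ell^2)^{1/2}.$$
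Hence $\E_\tau\|v\|_\ell^2\le C[F]_\tau^2$. The result follows, since
$\Cov_\tau(F,G)=e^{-\beta(r-2h)_+/\ell}\,\E_\tau\partial_vG$.
\end{proof}

\section{Stacks of membranes}
We now compare the stack with the Gaussian field whose energy is the smectic form
$$\cS(v):=\sum_k\big(\|\Delta v^k\|^2+\ell^{-4}\|v^{k+1}-v^k\|^2\big)
\asymp\sum_{q,\kappa}(|q|^4+\ell^{-4}\kappa^2)\,|\widehat v(q,\kappa)|^2 .$$

\subsection{Upper bound}
There are two new features. The gaps are no longer bounded by a multiple of $D$, so
the width of the bump must be adapted to the gap. We also need contact with a
specified neighbor, and the elastic force may push the other way. For these reasons we
estimate only the mean of the vector field, which is enough for linear observables.

\begin{proposition}\label{upper}
For the stack, every real linear function $F$ on $X$ satisfies
$$\Var F\le C\sup_{v\in X\setminus\{0\}}\frac{F(v)^2}{\cS(v)} .$$
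\end{proposition}
\begin{proof}
Take $u$ from Lemma \ref{hard} and put $w^k=u^{k+1}-u^k$. We shall prove
\begin{equation}\label{goal}
\sum_{k,x}\big(\E|w^k(x)|\big)^2\le C\ell^4\,\cE(u,u).
\end{equation}
Granting this, Jensen's inequality gives $\cS(\E u)\le C\cE(u,u)\le C\Var F$. Since
$\Var F=F(\E u)$, the proposition follows.

\paragraph{Step 1: choice of scale.}
Fix $k$ and $x$, and let $R_j=2^j\lceil\ell\rceil$. Let $E_j$ be the event that $j$ is
the least nonnegative integer with
\begin{equation}\label{scale}
g^{k-1}(z_\psi)+g^k(z_\psi)\le R_j^\alpha\qquad\text{for all }\psi\in\Psi_{R_j}(x).
\end{equation}
The left side is nonnegative and affine, with mean $2D$, while
$R_j^\alpha\ge2^{j/2}D$. By \eqref{tails}, the events $E_j$ partition $K$ up to a null
set, and
$$\PP(E_j)\le p_j:=C\exp(-c2^{j/2}).$$

\paragraph{Step 2: pushing to contact.}
Let $R=R_j$, and place $\psi\in\Psi_R(x)$ in layer $k$. Along the line $\ph+t\psi$,
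the gap $g^k$ decreases by $t\psi$, the gap $g^{k-1}$ increases by $t\psi$, and the
others are unchanged. Hence $1_{E_j}$ is constant on each such line. On $E_j$ the line
meets $K$ in an interval $I$, and $|I|\le R^\alpha$ by \eqref{scale}.

At the upper end of $I$ we have $g^k(y)=0$ for some $y\in\supp\psi$. For almost every
line, this end lies in the relative interior of a facet, and $u$ is absolutely
continuous on $I$ with end value equal to its trace. By Lemma \ref{hard}, $w^k(y)=0$
there. Consequently, at every point of $I$,
\begin{equation}\label{ftc}
\gamma_\psi(w^k)\le|w^k(y)|\le2\int_I\|\partial_\psi u\|_\infty\,dt .
\end{equation}
Let $U$ be the restriction of $\cH$ to $I$. The conditional density of $t$ is at least
$|I|^{-1}e^{-(\max U-\min U)}$. By \eqref{bump} we have
$0\le U''\le CR^{-2\alpha}$, and therefore
$$\max U-\min U\le R^\alpha|U'(t)|+C\qquad\text{for every }t\in I.$$
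Integrating \eqref{ftc} over the lines, we obtain
$$\E\big[\gamma_\psi(w^k)1_{E_j}\big]\le CR^\alpha\,
\E\big[e^{R^\alpha|\partial_\psi\cH|}\,\|\partial_\psi u\|_\infty1_{E_j}\big].$$
The force $\partial_\psi\cH=\sum_yV'(\Delta\ph^k(y))\Delta\psi(y)$ has mean zero, by
translation invariance and $\sum_y\Delta\psi(y)=0$. It satisfies \eqref{conc} with
$L=CR^{-\alpha}$. Thus $\E e^{4R^\alpha|\partial_\psi\cH|}\le C$, and H\"older's
inequality gives
\begin{equation}\label{contact}
\E\big[\gamma_\psi(w^k)1_{E_j}\big]\le
CR_j^\alpha\,p_j^{1/4}\big(\E\|\partial_\psi u\|_\infty^2\big)^{1/2}.
\end{equation}

\paragraph{Step 3: summation.}
On $E_j$ apply the zeros estimate \eqref{zeros} with $R=R_j$. By \eqref{contact} and
the Cauchy--Schwarz inequality,
$$\E|w^k(x)|\le C\sum_{j\ge0}R_j^\alpha p_j^{1/4}
\Big(\sum_{\psi\in\Psi_{R_j}(x)}\E\|\partial_\psi u\|_\infty^2
+\E\|\nabla^2w^k\|_{B(x,5R_j)}^2\Big)^{1/2}.$$
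Take the Euclidean norm in $(k,x)$, and use Minkowski's inequality and \eqref{bessel}.
The result is at most
$$C\sum_{j\ge0}R_j^\alpha p_j^{1/4}\big(\ell^{-d}R_j^{2d}+R_j^d\big)^{1/2}
\cE(u,u)^{1/2}
\le C\ell^{\alpha+d/2}\,\cE(u,u)^{1/2}\sum_{j\ge0}2^{j(\alpha+d)}p_j^{1/4}.$$
The series converges and $\alpha+d/2=2$. This proves \eqref{goal}.
\end{proof}

\subsection{Intermediate estimate: chains of small gaps}
To deform the stack we need room between the layers. For an integer $h\ge1$ and
$\xi\in\T$, we measure it by
$$m_\xi^k:=\min_{|y-\xi|<h}g^k(y).$$

\begin{lemma}\label{chains}
There are a constant $\delta=\delta(d,\lambda)>0$ and an integer $h\asymp\ell$ with
the following properties. For the stack and for the periodic slab,
\begin{equation}\label{onegap}
\PP(m_\xi^k\le2\delta D)\le1/8 .
\end{equation}
For the stack, and any set $I$ of $r<n$ consecutive indices,
\begin{equation}\label{manygaps}
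\PP(m_\xi^k\le2\delta D\text{ for all }k\in I)\le Ce^{-c\sqrt r}.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{tails} we can fix $\delta\le1/8$ so that
$\PP(g^k(\xi)\le5\delta D)\le1/16$. Let $h=\max(1,\lfloor\beta\ell\rfloor)$, with
$\beta\le1/9$ to be chosen. Put
$$Z_y^k=g^k(\xi)-2g^k(y)+g^k(2y-\xi),\qquad Y^k=\max_{|y-\xi|<h}|Z^k_y| .$$
Since $g^k(2y-\xi)\ge0$ on $K$, we have the Harnack type inequality
\begin{equation}\label{harnack}
2m_\xi^k\ge g^k(\xi)-Y^k .
\end{equation}

If $h=1$, then $Y^k=0$. Otherwise $h\le\beta\ell\le N/9$. The second difference
$Z_y^k$ annihilates affine functions, so Lemma \ref{morrey} gives
$$|Z^k_y-Z^k_{y'}|\le Ch^\alpha(|y-y'|/h)^{1/2}\|\Delta g^k\| .$$
Each $Z_y^k$ is linear in $\ph$ and centered, and $Z_\xi^k=0$. By \eqref{conc}, this
process has sub-Gaussian increments for the metric $Ch^\alpha(|y-y'|/h)^{1/2}$. Its
covering numbers at radius $sh^\alpha$, $0<s\le C$, are at most $Cs^{-2d}$. Dudley's
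entropy bound \cite[Section 8.1]{Vershynin} yields
$\E Y^k\le Ch^\alpha\le C\beta^\alpha D$. We fix $\beta$ so that
$\E Y^k\le\delta D/16$. Then $\PP(Y^k\ge\delta D)\le1/16$, and \eqref{onegap} follows
from \eqref{harnack}.

For the stack, $\sum_{k\in I}Y^k$ has mean at most $rD/8$ and satisfies \eqref{conc}
with $L=CD\sqrt r$. Hence
$$\PP\Big(\sum_{k\in I}Y^k\ge rD/4\Big)\le e^{-cr}.$$
Next consider the linear function $F=\sum_{k\in I}(g^k(\xi)-D)$. By \eqref{sobolev},
$$F(v)^2\le r\sum_k\|v^{k+1}-v^k\|_\infty^2\le CrD^2\cS(v).$$
Proposition \ref{upper} gives $\E F^2\le CrD^2$, so
$\PP(|F|\ge rD/4)\le Ce^{-c\sqrt r}$ by \eqref{tails}. Outside these two events,
\eqref{harnack} gives $\sum_{k\in I}m_\xi^k>rD/4\ge2\delta rD$. This proves
\eqref{manygaps}.
\end{proof}

\subsection{Lower bound}
\begin{proposition}\label{lower}
For the stack and $(q,\kappa)\ne0$, we have
$\E|\widehat\ph(q,\kappa)|^2\ge c\,(|q|^4+\ell^{-4}\kappa^2)^{-1}$. For the periodic
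slab and every $q$, we have $\E|\widehat\ph(q)|^2\ge c\,(|q|^4+\ell^{-4})^{-1}$.
\end{proposition}
\begin{proof}
Take $\delta$ and $h$ from Lemma \ref{chains}, and put
$L_\xi^k=(m_\xi^k/(\delta D)-1)_+$.

\paragraph{Case 1: the stack.}
We modify a plane wave so that layers which nearly touch move together. For each
$\xi$, give the edge from $k$ to $k+1$ of the cycle $\Z/n\Z$ the length $L_\xi^k$. Let
$\rho_\xi$ be the resulting shortest path pseudometric. Define
$$b_\xi^k=\frac{\sum_j(1-\rho_\xi(k,j))_+\,e^{i\kappa j}}{\sum_j(1-\rho_\xi(k,j))_+},
\qquad u^k(x)=e^{iq\cdot x}\sum_\xi\omega_h(x-\xi)\,b_\xi^k .$$
The denominator is at least $1$, so $u$ is bounded and Lipschitz on $X$. Suppose that
$g^k(y)\le\delta D$. Then $L_\xi^k=0$ whenever $|y-\xi|<h$. For these $\xi$ we have
$b_\xi^k=b_\xi^{k+1}$, and so $u^{k+1}(y)=u^k(y)$. Thus Lemma \ref{mw} applies to $u$
with its mean subtracted. The subtraction does not change $\Delta u$ or
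$\widehat u(q,\kappa)$. It does not change $\tr(u'\overline{u'})$ either, because
$u'$ annihilates constants.

Let $J_\xi^k$ be the largest graph distance in the cycle from $k$ to an index $j$ with
$\rho_\xi(k,j)\le1$. If $J_\xi^k\ge r$, then one of the two runs of $r$ edges starting
at $k$ has $m_\xi\le2\delta D$ throughout. By Lemma \ref{chains},
\begin{equation}\label{J}
\PP(J_\xi^k\ge1)\le1/4,\qquad \E(J_\xi^k)^5\le C .
\end{equation}
Write $M=nN^d$ and $F=\widehat\ph(q,\kappa)$. We estimate the three terms in Lemma
\ref{mw} which involve $u$.

\emph{The left side.} We have $|b_\xi^k|\le1$, and $b_\xi^k=e^{i\kappa k}$ if
$J_\xi^k=0$. By \eqref{J},
$$\operatorname{Re}\E\,\partial_uF
=M^{-1/2}\sum_{k,\xi}\operatorname{Re}\E\big[e^{-i\kappa k}b_\xi^k\big]
\ge\tfrac12M^{1/2}.$$

\emph{The bending term.} Write $u^k=e^{iq\cdot x}(e^{i\kappa k}+f^k)$, where
$f^k=\omega_h*(b^k-e^{i\kappa k})$. Since
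$|b_\xi^k-e^{i\kappa k}|\le|\kappa|J_\xi^k$, we have
$\E|\nabla^sf^k(x)|^2\le C\kappa^2h^{-2s}$ for $s=0,1,2$. The product rule, with
$|\kappa|\le\pi$ and $h\asymp\ell$, gives
$$\E\|\Delta u\|^2\le CM\big(|q|^4+\kappa^2(|q|^4+|q|^2h^{-2}+h^{-4})\big)
\le CM(|q|^4+\ell^{-4}\kappa^2).$$

\emph{The trace term.} The space $X$ splits into finitely many polyhedral cells, on
each of which every minimum and positive part above is given by one fixed branch. On
such a cell, $u$ is a smooth function of the affine functions $m_\xi^s$. Hence
$$u'=\sum_{\xi,s}v_{\xi,s}\otimes dm_\xi^s,\qquad
v_{\xi,s}^k(x)=e^{iq\cdot x}\,\omega_h(x-\xi)\,
\frac{\partial b_\xi^k}{\partial m_\xi^s}.$$
Here $dm_\zeta^j(v)=v^{j+1}(y)-v^j(y)$ for some $y$ with $|y-\zeta|<h$. Let $T$ be the
square matrix with entries $dm_\zeta^j(v_{\xi,s})$. These vanish unless
$|\zeta-\xi|<2h$. Since $\omega_h\le Ch^{-d}$,
\begin{equation}\label{trace}
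|\tr(u'\overline{u'})|=|\tr(T\overline T)|
\le\sum_{\xi,s,\zeta,j}|dm_\zeta^j(v_{\xi,s})|^2
\le Ch^{-d}\sum_{\xi,k,s}\Big|\frac{\partial b_\xi^k}{\partial m_\xi^s}\Big|^2 .
\end{equation}
Fix $\xi$ and $k$, and write $J=J_\xi^k$. The derivative of the weight
$(1-\rho_\xi(k,j))_+$ with respect to $m_\xi^s$ has modulus at most $1/(\delta D)$. It
vanishes unless $\rho_\xi(k,j)\le1$ and the edge $s$ lies on the chosen shortest path
from $k$ to $j$. In that case both $j$ and $s$ are within $J$ of $k$, and
$|e^{i\kappa j}-b_\xi^k|\le2|\kappa|J$. By the quotient rule,
$$\sum_s\Big|\frac{\partial b_\xi^k}{\partial m_\xi^s}\Big|^2
\le(2J+1)\Big(\frac{(2J+1)\,2|\kappa|J}{\delta D}\Big)^2\le C\kappa^2D^{-2}J^5 .$$
By \eqref{J}, the expectation of \eqref{trace} is at most
$CMh^{-d}D^{-2}\kappa^2\le CM\ell^{-4}\kappa^2$.

Lemma \ref{mw} now reads $M/4\le CM(|q|^4+\ell^{-4}\kappa^2)\,\E|F|^2$, as required.

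\paragraph{Case 2: the periodic slab.}
Take $b_\xi=\min(1,L_\xi^0,L_\xi^1)$ and $u=e^{iq\cdot x}(\omega_h*b)$. Then $u(y)=0$
whenever a gap at $y$ is at most $\delta D$. By \eqref{onegap}, $\E b_\xi\ge3/4$, so
$F=\widehat\ph(q)$ satisfies $\E\,\partial_uF\ge\frac34N^{d/2}$. Since $0\le b\le1$,
we have $\|\Delta u\|^2\le CN^d(|q|^4+h^{-4})$. Finally,
$|\partial b_\xi/\partial m_\xi^s|\le1/(\delta D)$, so the computation \eqref{trace}
bounds the trace by $CN^dh^{-d}D^{-2}\le CN^d\ell^{-4}$. Lemma \ref{mw} completes the
proof.
\end{proof}

\section{Main results and corollaries}
We can now state Helfrich's law for the stack of Section \ref{models}.

\begin{theorem}\label{main}
Let $d\in\{2,3\}$, and let $V$ be smooth and even with
$\lambda^{-1}\le V''\le\lambda$. There are $c,C>0$, depending only on $d$ and
$\lambda$, such that the following holds. For every $D\ge1$, $n\ge2$ and
$N\ge\max(\ell,3)$, where $\ell=D^{2/(4-d)}$, and for every $(q,\kappa)\ne0$,
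$$\frac{c}{|q|^4+\ell^{-4}\kappa^2}\le\E|\widehat\ph(q,\kappa)|^2
\le\frac{C}{|q|^4+\ell^{-4}\kappa^2}.$$
Equivalently, the covariance matrix of the stack lies between two constant multiples
of that of the Gaussian field on $X$ with density proportional to $e^{-\cS/2}$.
\end{theorem}
\begin{proof}
For the upper bound, apply Proposition \ref{upper} to the real and imaginary parts of
$\widehat\ph(q,\kappa)$. The lower bound is Proposition \ref{lower}. Both covariance
matrices are diagonal in the Fourier basis, by translation invariance.
\end{proof}

The natural shape for a smectic sample has about $(N/\ell)^2$ layers.

\begin{corollary}[Landau--Peierls fluctuations]
If in addition $N\ge2\ell$ and $n=\lceil(N/\ell)^2\rceil$, then
$$\E\,\ph^k(x)^2\asymp\begin{cases}D^2\log(N/\ell),&d=2,\\ D^2,&d=3.\end{cases}$$
\end{corollary}
\begin{proof}
The variance is $(nN^d)^{-1}\sum_{(q,\kappa)\ne0}\E|\widehat\ph(q,\kappa)|^2$. The
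terms with $q=0$ contribute at most $C\ell^4nN^{-d}\le CD^2$. For $q\ne0$, the number
$a=\ell^2|q|^2$ is at least $1/n$, so
$n^{-1}\sum_\kappa(a^2+\kappa^2)^{-1}\asymp(a+a^2)^{-1}$. The remaining terms are
therefore comparable to
$$N^{-d}\sum_{q\ne0}\frac{\ell^2}{|q|^2(1+\ell^2|q|^2)} .$$
This has order $\ell^2\log(N/\ell)$ if $d=2$, and order $\ell$ if $d=3$.
\end{proof}

\subsection{One membrane between two walls}
\begin{theorem}\label{main_slab}
Let $d,V,D,N$ be as in Theorem \ref{main}. Consider the slab, with any
$\Lambda\subset\T$ and any boundary values. If $F$ and $G$ are Lipschitz and depend
only on the heights in $A$ and $B$, then
$$|\Cov(F,G)|\le Ce^{-c\dist(A,B)/\ell}[F][G].$$
In particular,
$$|\Cov(\ph(x),\ph(y))|\le CD^2e^{-c|x-y|/\ell}
\qquad\text{and}\qquad\Var F\le C\ell^4\,\E\|F'\|^2 .$$
For the periodic slab, $\E|\widehat\ph(q)|^2\asymp(|q|^4+\ell^{-4})^{-1}$ for all $q$.
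\end{theorem}
\begin{proof}
The first claim is Proposition \ref{decay}. The next two follow from
$[\ph(x)]\le CD$, which is \eqref{sobolev}, and from $[F]^2\le\ell^4\E\|F'\|^2$. For
the last, take $F=G$ equal to the real or imaginary part of $\widehat\ph(q)$, and use
Proposition \ref{lower}.
\end{proof}

\begin{corollary}
The membrane on $\Z^d$ confined to $[-D,D]$ has exactly one Gibbs measure, and this
measure satisfies \eqref{template2}.
\end{corollary}
\begin{proof}
Existence follows from compactness. Embed $\Lambda=B(0,L)$ in a much larger torus, and
join two boundary conditions with values in $[-D,D]$ by a segment, parametrized by
$s\in[0,1]$. For a local Lipschitz function $F$ we have
$\frac{d}{ds}\E F=-\Cov(F,G)$, where $G=\partial\cH/\partial s$. Within $\Lambda$, the
function $G$ depends only on sites at distance at most $2$ from the complement, and
$\|G'\|\le CDL^{d/2}$. By Theorem \ref{main_slab}, the derivative tends to zero as
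$L\to\infty$, uniformly in the boundary conditions. Hence the Gibbs measure is unique
and is the limit of the finite volume measures. The bound \eqref{template2} passes to
this limit.
\end{proof}

\begin{remark}
Taking $q=0$ in Theorem \ref{main_slab} gives
$\sum_x\Cov(\ph(0),\ph(x))\asymp\ell^4=D^2\ell^d$. So the Poincar\'e constant has
exact order $\ell^4$, and \eqref{template2} fails if $\ell$ is replaced by a length
that is $o(\ell)$ as $D\to\infty$. All our results are up to constants. We do not
identify the numerical coefficient in Helfrich's law, nor the exact decay rate as
$|x-y|\to\infty$ at fixed $D$.
\end{remark}

\appendix
\section{Local approximation on the lattice}\label{appA}
\begin{proof}[Proof of Lemma \ref{morrey}]
Choose a smooth $\chi$, supported in $(-1,1)^d$, whose integer translates sum to $1$.
Define
$$\tilde v(x)=\sum_{z\in\Z^d}\chi(x-z)\big(v(z)+\nabla v(z)\cdot(x-z)\big).$$
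This function interpolates $v$. On a cell $z+[0,1]^d$, its second derivatives depend
linearly on the values of $v$ in $z+\{0,1,2\}^d$, and they vanish if $v$ is affine on
that set. They are therefore bounded by $C\|\nabla^2v\|_{z+\{0,1,2\}^d}$. With
$Q=[-3R,3R]^d$, summation gives $|\tilde v|_{W_2^2(Q)}\le C\|\nabla^2v\|_{B(0,4R)}$.

For $d\le3$, the space $W_2^2$ of the unit cube embeds in $C^{1/2}$. By the
Bramble--Hilbert lemma and scaling, there is an affine $p$ with
$|\tilde v-p|_{C^{1/2}(Q)}\le CR^{\alpha-1/2}|\tilde v|_{W_2^2(Q)}$. Adding a constant
to $p$ does not change this seminorm, so we may arrange $p(0)=v(0)$.
\end{proof}

\section{Variance bounds under hard constraints}\label{appB}
\begin{proof}[Proof of Lemma \ref{hard}]
Take $w$ and $u_\tau$ as in \eqref{HSrep}. Then
$\cE_\tau(u_\tau,u_\tau)=\Var_\tau F$. Let $P_\tau$ be the Poincar\'e constant of
$\mu_\tau$ for the norm $\|\cdot\|_\ell$. From
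$\E_\tau\|u_\tau\|_\ell^2=\Cov_\tau(F,w)$ we get
$\E_\tau\|u_\tau\|_\ell^2\le P_\tau\Var_\tau F$. The Poincar\'e constant of a
log-concave measure is at most a universal multiple of its second moment \cite{Bobkov}.
So $\E_\tau\|u_\tau\|_\ell^2$ stays bounded as $\tau\to\infty$. This bound depends on
the size of the system, and is used only for compactness.

On each bounded part of $K$, the density of $\mu_\tau$ converges uniformly to that of
$\mu$, which is bounded below there. Along a subsequence, $u_\tau$ therefore converges
weakly in $H^1(K\cap\{\|\ph\|<r\})$, for every $r$, to a field $u$. Since
$\cH_\tau''\ge\cH''\ge0$, lower semicontinuity gives $u\in H^1(K,\mu;X)$ and
$\cE(u,u)\le\Var F$.

Let $G$ be Lipschitz. By the Cauchy--Schwarz inequality, the contribution to
$\E_\tau\partial_{u_\tau}G$ from outside $K\cap\{\|\ph\|<r\}$ tends to zero as
$\tau\to\infty$ and then $r\to\infty$. Thus $\Cov(F,G)=\E\,\partial_uG$. The choice
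$G=F$ gives $\E\,\partial_uF=\Var F$. Functions $G$ supported in the interior of $K$
give $\partial_u\cH-\operatorname{div}u=F-\E F$. Green's formula then shows that
$\int_{\partial K}G\,\langle u,\nu\rangle_\ell\,e^{-\cH}=0$ for all
$G\in C_c^\infty(X)$, where $\nu$ is the unit normal. Hence the normal trace of $u$
vanishes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{mw}]
Mollify $u$ on a small scale. As the gaps are affine, the hypothesis persists with
$\epsilon/2$ in place of $\epsilon$. The mollified fields and their Jacobians converge
boundedly almost everywhere. So we may assume that $u$ is smooth, with bounded
derivatives.

Write $\mathsf Av=\partial_v\cH-\operatorname{div}v$. If $v$ is tangent to the facets
of $K$, integration by parts produces no boundary term, and
$\E\,\partial_vG=\E[G\,\mathsf Av]$. Let $v$ be the real or the imaginary part of $u$.
Differentiating the identity $\partial_vg=0$ near $\{g=0\}$ shows that $\partial_vv$
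is also tangent to the facets. Therefore $\E\,\mathsf A(\partial_vv)=0$. A direct
computation gives
$$\partial_v(\mathsf Av)=\cH''(v,v)+\tr(v'v')+\mathsf A(\partial_vv).$$
Taking $G=\mathsf Av$, we obtain $\E(\mathsf Av)^2=\E[\cH''(v,v)+\tr(v'v')]$. Adding
the identities for the two parts of $u$ yields
$$\E|\mathsf Au|^2\le\E\big[\lambda\|\Delta u\|^2+\tr(u'\overline{u'})\big].$$
Now apply the Cauchy--Schwarz inequality to $\E\,\partial_uF=\E[F\,\mathsf Au]$.
\end{proof}

\end{document}
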